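\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A (Existence of the spin-glass phase)}
\newtheorem*{theoremB}{Theorem B (Multiplicity of pure states)}
\newtheorem*{theoremC}{Theorem C (Multiplicity of ground states)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}

\title{The Edwards--Anderson spin glass on non-amenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the Edwards--Anderson model on a non-amenable unimodular transitive graph, such as a regular tiling of hyperbolic space or a Cayley graph of a non-amenable group. For every atomless law of the couplings, we prove that the Gibbs state is almost surely not unique at all sufficiently low positive temperatures. If the graph is sofic and the couplings are integrable with a density, there is a continuum of pure states and the Edwards--Anderson order parameter is positive. At zero temperature, integrability alone gives a continuum of ground states. The proofs combine a bound on the transition set between two replicas with an isoperimetric inequality.
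\end{abstract}

\section{Introduction}

Section \ref{setting} describes the model and the theorems. Section \ref{motivation} places them in the literature and explains where the method comes from.

\subsection{Setting and results}\label{setting}

Let $G=(V,E)$ be an infinite, connected, vertex-transitive simple graph of finite degree $d$, with a base vertex $o$. We assume throughout that $G$ is unimodular and non-amenable (see section \ref{profile}). Then the transition operator $P$ of the simple random walk has norm $\rho<1$ on $\ell^2(V)$. We write $B_r(v)$ for the ball of radius $r$ around $v$, and $B_r:=B_r(o)$.

For theorem B we also assume that $G$ is \emph{sofic}. This means that there are finite graphs $G_n$ with degrees at most $d$ such that, for every $r$, the proportion of vertices of $G_n$ whose rooted $r$-ball is isomorphic to $B_r$ tends to one. The regular tilings of hyperbolic spaces by compact polytopes satisfy all these conditions. So do the Cayley graphs of non-amenable residually finite groups.

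Let the couplings $J=(J_e)_{e\in E}$ be independent real random variables with a common law $Q$. For a function $X$ on $V$ and an edge $e=\{v,w\}$ we put $X_e:=X_vX_w$. The energy of $\sigma\in\{-1,1\}^V$ in a finite set $\Lambda\subset V$ is
\begin{equation}\label{EA}
H_\Lambda(J,\sigma):=-\sum_{e\cap\Lambda\neq\varnothing}J_e\sigma_e .\tag{EA}
\end{equation}
The \emph{Gibbs states} at inverse temperature $\beta\in(0,\infty)$ are defined from (\ref{EA}) in the usual way (see section \ref{gibbs}), and the extremal ones are called \emph{pure}. A \emph{ground state} is a configuration $\sigma$ such that, for every finite $\Lambda$, no change of the spins in $\Lambda$ lowers $H_\Lambda$. The cases of main interest are the standard Gaussian law and the uniform law on $\{-1,1\}$, although we never use symmetry of $Q$.

In all expectations, $\e$ denotes a uniformly chosen edge at $o$, independent of everything else. Define
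$$\kappa(\beta):=\sup_{c\in\R}\int\frac{Q(dx)}{\cosh^2(\beta x+c)} .$$

\begin{theoremA}
If $\kappa(\beta)<1-\rho$, then for almost every $J$ there is more than one Gibbs state at inverse temperature $\beta$. This condition holds for all large $\beta$ if every atom of $Q$ has mass less than $1-\rho$, and in particular if $Q$ has no atoms.
\end{theoremA}

For small $\beta$ the Gibbs state is almost surely unique, by the standard comparison with subcritical percolation \cite{Newman}. Theorem A therefore gives a phase transition at positive temperature. It covers the $\pm1$ model when $\rho<1/2$.

When $Q$ has a density $p$, set
$$\omega(\beta):=\frac65\int|p(x+1/\beta)-p(x)|\,dx .$$
This tends to zero as $\beta\to\infty$, by continuity of translations in $L^1$.

\begin{theoremB}
Let $G$ be sofic, let $Q$ have a density and a finite first moment, and assume that $\omega(\beta)<1-\rho$. Then for almost every $J$ there is a continuum of pure states. More precisely, there are atomless probability measures $w_J$ on the pure states, measurable in $J$, such that two independent samples $\pi,\pi'$ of $w_J$ satisfy
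$$\EE\big[\pi(\sigma_o)^2\big]\geq1-\frac{\omega(\beta)}{1-\rho}>0,\qquad
\EE\big[(\pi(\sigma_\e)-\pi'(\sigma_\e))^2\big]\geq2\big(1-\rho-\omega(\beta)\big)>0 .$$
\end{theoremB}

The first quantity is the Edwards--Anderson order parameter. The second inequality says that the states differ on a positive density of edges. For standard Gaussian couplings we have $\kappa(\beta)\leq\sqrt{2/\pi}\,\beta^{-1}$ and $\omega(\beta)\leq\frac65\sqrt{2/\pi}\,\beta^{-1}<\beta^{-1}$. The conditions on $\beta$ in both theorems then hold for all
$$\beta\geq\frac1{1-\rho}.$$

\begin{theoremC}
Let $Q$ have a finite first moment. Then for almost every $J$ there is a continuum of ground states. More precisely, there are atomless probability measures $\mu_J$ on the ground states, measurable in $J$, such that two independent samples $\sigma,\sigma'$ of $\mu_J$ satisfy
$$\PP(\sigma_\e\neq\sigma'_\e)\geq\frac{1-\rho}2 .$$
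\end{theoremC}

We do not locate the critical temperature, and we do not know whether soficity can be dropped from theorem B. The method gives no information on $\Z^n$, where $\rho=1$.

\subsection{Motivation}\label{motivation}

The model (\ref{EA}) was proposed by Edwards and Anderson \cite{EA} as a description of disordered magnets. Two questions have dominated its mathematical study. Is there a phase transition at positive temperature? If so, is there a single pair of states related by the global spin flip, or are there many? We refer to \cite{Newman,NS} for background. The theorems above answer the first question, for atomless couplings, on all non-amenable unimodular transitive graphs. They answer the second on all sofic ones, and on all of them at zero temperature.

\subsubsection{Spin glasses on trees and lattices}

The closest earlier results concern trees. The transition on the Bethe lattice was established by Chayes, Chayes, Sethna and Thouless \cite{CCST}, and general trees were treated by Pemantle and Peres \cite{PP}. Non-uniqueness of ground states on trees was studied by Tessler \cite{Tessler} and B\"aumler \cite{Baumler}. A tree has no frustration: a change of variables makes all couplings non-negative, and the model can be analysed by recursion. Neither property survives on a tiling of the hyperbolic plane.

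On $\Z^n$, Chatterjee \cite{Chatterjee} proved several glassy properties of finite-volume ground states, including chaos in the disorder. Many Gibbs states have been exhibited for certain long-range spin glasses \cite{GNS}. We are not aware of an earlier proof, for symmetric couplings, that the Gibbs state or the pair of ground states fails to be unique on a regular hyperbolic tiling.

For the ferromagnet on such tilings, uncountably many low-temperature states were constructed by Series and Sinai \cite{SS}; see \cite{DCL,Vereecke} for extremality. These constructions perturb an explicit configuration whose excitations cost energy proportional to their size. No such configuration is available for a spin glass.

\subsubsection{The transition set and the isoperimetric inequality}

Our strategy bears a resemblance to Mramor's construction of minimisers of the Allen--Cahn equation on hyperbolic graphs \cite{Mramor}. That construction uses no barriers. A variation of the minimiser bounds the transition set between the two phases. An isoperimetric inequality then bounds the region occupied by the wrong phase. The boundary terms in these estimates are overcome by distributing them over exponentially many separating sets, far from the base vertex.

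In our setting each ingredient is different. There is no known phase to compare with, so the wrong region is the set on which two replicas disagree. Its boundary is small because a single coupling can be varied (lemma \ref{unique_soft} and proposition \ref{gibbs_limit}). In place of separating sets we use averages along the random walk, which the isoperimetric inequality pushes out of every finite set (lemma \ref{ip}). The estimates of \cite{Mramor} themselves rely on a ferromagnetic interaction and are not used here.

\subsubsection{Invariant processes and variational principles}

Several ideas are borrowed. Recovering information at infinity from linear statistics goes back to Kesten and Stigum \cite{KS}. The spectral bound for factors of independent variables, a special case of lemma \ref{ip}, is known \cite{LN,BSV}. Hutchcroft \cite{Hutchcroft} applied the spectral theory of invariant processes to the ferromagnetic Ising model on non-amenable groups.

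Obtaining Gibbs states by lowering the free energy is an idea of Holley \cite{Holley}, developed for sofic approximations by Shriver \cite{Shriver}. Local changes of the disorder are a standard tool since Aizenman and Wehr \cite{AW}. The alternative between a pure state and an uncountable mixture, which appears in the proof of theorem B, has a counterpart for the free Potts state on trees due to Jiang and Lang \cite{JL}.

\subsection{Outline}

In section \ref{graphs} we prove an isoperimetric inequality for invariant processes and deduce a zero-one law for limits of local rules. In section \ref{variational} we minimise the energy, or the free energy, among local rules, and we estimate the transition set. Section \ref{control} contains the main lemma and the proofs of the theorems. An entropy computation is carried out in appendix \ref{appendix}.

\section{Non-amenable graphs}\label{graphs}

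\subsection{Mass transport and the isoperimetric profile}\label{profile}

The graph $G$ is \emph{non-amenable} if there is an $h>0$ such that every finite $\Lambda\subset V$ satisfies
\begin{equation}\label{IP}
\#\{e\in E \mid e\text{ joins }\Lambda\text{ to }V\setminus\Lambda\}\geq h\,\#\Lambda .\tag{IP}
\end{equation}
By the discrete Cheeger inequality, (\ref{IP}) implies $\rho\leq\sqrt{1-(h/d)^2}<1$; see \cite[Chapter 6]{LP}. In particular, the spectrum of $P$ on $\ell^2(V)$ lies in $[-\rho,\rho]$.

The graph is \emph{unimodular} if
\begin{equation}\label{MT}
\sum_{v\in V}T(o,v)=\sum_{v\in V}T(v,o)\tag{MT}
\end{equation}
for every $T:V\times V\to[0,\infty]$ that is invariant under the diagonal action of $\Aut(G)$. The identity extends to signed $T$ when the sums converge absolutely. All Cayley graphs are unimodular \cite[Chapter 8]{LP}.

\subsection{An isoperimetric inequality for invariant processes}

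A real process $X=(X_v)_{v\in V}$ is \emph{invariant} if its law is preserved by $\Aut(G)$. Its tail $\sigma$-field $\mathcal T_X$ is the intersection over $r$ of the $\sigma$-fields generated by $(X_v)_{v\notin B_r}$.

\begin{lemma}\label{ip}
Let $X$ be invariant with $\EE[X_o^2]<\infty$, and put $M:=\EE[X_o\mid\mathcal T_X]$. Then
$$\EE[X_\e]\leq\rho\,\EE[X_o^2]+(1-\rho)\,\EE[M^2].$$
\end{lemma}

For a process with values $\pm1$ this reads $(1-\rho)\,\EE[1-M^2]\leq2\,\PP(X_\e=-1)$. The density of the transition set thus controls the part of $X$ that is not determined at infinity.

\begin{proof}
Consider the processes $Y=q(P)X$, where $q$ is a real polynomial, with the inner product $\langle Y,Y'\rangle:=\EE[Y_oY'_o]$. Let $\mathcal H$ be the completion of this space. The map $Y\mapsto Y_o$ extends to an isometry from $\mathcal H$ into $L^2$. By Jensen's inequality and invariance, $P$ is a contraction on $\mathcal H$. It is self-adjoint by (\ref{MT}), applied to $T(v,w)=\mathbf 1_{\{v,w\}\in E}\,\EE[Y_vY'_w]$.

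Let $\phi(t):=\max\{t-\rho,0\}$ and $Y:=\phi(P)X\in\mathcal H$. We claim that $Y_o$ is $\mathcal T_X$-measurable, up to null sets. Choose polynomials $q_k\to\phi$ uniformly on $[-1,1]$. Then
$$\sum_{v\in V}q_k(P)(o,v)\,X_v\longrightarrow Y_o\quad\text{in }L^2 .$$
The function $\phi$ vanishes on $[-\rho,\rho]$, so the norm of $q_k(P)$ on $\ell^2(V)$ tends to zero. In particular $q_k(P)(o,v)\to0$ for each $v$. Hence the terms with $v\in B_r$ can be omitted without changing the limit, for any fixed $r$. This proves the claim.

Put $s:=\langle X,Y\rangle\geq0$. By the claim, $s=\EE[MY_o]$. Since $\phi^2\leq(1-\rho)\phi$ on $[-1,1]$, we also have $\EE[Y_o^2]\leq(1-\rho)s$. The Cauchy--Schwarz inequality now gives $s^2\leq(1-\rho)s\,\EE[M^2]$, so $s\leq(1-\rho)\EE[M^2]$. Finally $t\leq\rho+\phi(t)$, and therefore
$$\EE[X_\e]=\langle X,PX\rangle\leq\rho\,\EE[X_o^2]+s .\qedhere$$
\end{proof}

\subsection{Local rules and their limits}

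On any graph with degrees at most $d$, put independent couplings of law $Q$ on the edges and independent uniform labels $U_v\in[0,1]$ on the vertices. One label can be split into countably many independent ones, so fresh labels are always available. They are almost surely distinct, and can be used to order any finite set of vertices.

\begin{definition}
A \emph{local rule} $f$ assigns a spin to each vertex $v$. The spin is a Borel function of the isomorphism class of the rooted ball $B_r(v)$, marked with its couplings and labels, for some $r=r(f)$. On $G$, we write $\mu^f_J$ for the conditional law of the resulting configuration given $J$. The rule is \emph{symmetric} if $\mu^f_J$ is almost surely invariant under $\sigma\mapsto-\sigma$.
\end{definition}

The rule that assigns independent fair signs is symmetric. We say that rules $f_k$ converge to a measurable family $\mu=(\mu_J)$ of probability measures if
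\begin{equation}\label{convergence}
\EE\big[g(J)\,\mu^{f_k}_J(C)\big]\longrightarrow\EE\big[g(J)\,\mu_J(C)\big]
\end{equation}
for every integrable $g$ and every cylinder set $C\subset\{-1,1\}^V$.

Every sequence of rules has a convergent subsequence. Indeed, there are countably many cylinder sets, so weak-$*$ compactness in $L^\infty$ and a diagonal argument provide limits $\mu_J(C)$. For almost every $J$ these are non-negative, normalised and finitely additive, and so they define a probability measure.

We call a limit of symmetric rules a \emph{local limit}. For a local limit, $\mu_J$ is almost surely invariant under the spin flip, and the joint law of $J$ and a sample of $\mu_J$ is invariant under $\Aut(G)$. Both properties pass to the limit in (\ref{convergence}).

\begin{lemma}\label{zero_one}
Let $\mu$ be a local limit and, given $J$, let $\sigma,\sigma'$ be independent samples of $\mu_J$.
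\begin{itemize}
\item[(a)] We have $\EE[\sigma_\e\sigma'_\e]\leq\rho$.
\item[(b)] If an event $A$ determined by $(J,\sigma,\sigma')$ is invariant up to null sets under every automorphism, then $\PP(A)\in\{0,1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X_v$ be a bounded Borel function of the restriction of $(J,\sigma,\sigma')$ to $B_r(v)$, defined equivariantly under $\Aut(G)$. We first show that
\begin{equation}\label{gap}
\EE[X_\e]\leq\rho\,\EE[X_o^2]+(1-\rho)\big(\EE[X_o]\big)^2 .
\end{equation}
Let $f_k\to\mu$. Suppose for the moment that $\sigma$ and $\sigma'$ are instead produced by $f_k$ and $f_l$, with the same couplings and independent labels. Then $X_v$ depends only on independent variables within a bounded distance of $v$. So $\mathcal T_X$ is trivial by Kolmogorov's zero-one law, and (\ref{gap}) follows from lemma \ref{ip}.

Each expectation in (\ref{gap}) is a finite sum of terms $\EE[g(J)\mu^{f_k}_J(C)\mu^{f_l}_J(C')]$ with $g$ bounded. We let first $l\to\infty$ and then $k\to\infty$. By (\ref{convergence}), this proves (\ref{gap}) for the samples of $\mu_J$.

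For (a), take $X_v=\sigma_v\sigma'_v$. Here $\EE[X_o]=\EE[\mu_J(\sigma_o)^2]=0$ by flip symmetry.

For (b), let $X^r_o$ be the conditional probability of $A$ given the data in $B_r$. The automorphisms fixing $o$ induce a finite group of permutations of $B_r$. By averaging over this group we may choose a version of $X^r_o$ that is invariant under it, and then extend it equivariantly to all vertices. The variable $X^r_v$ is a version of the conditional probability of $A$ given the data in $B_r(v)$. It therefore tends to $\mathbf 1_A$ in $L^2$ as $r\to\infty$. In the limit, (\ref{gap}) becomes $\PP(A)\leq\rho\,\PP(A)+(1-\rho)\PP(A)^2$. Since $\rho<1$, this forces $\PP(A)\in\{0,1\}$.
\end{proof}

\section{The variational problem}\label{variational}

\subsection{Gibbs states}\label{gibbs}

For a finite set $\Lambda$ and a configuration $\sigma$, let $\gamma^J_\Lambda(\cdot\mid\sigma)$ be the probability measure that gives weight
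$$Z_\Lambda(J,\sigma)^{-1}e^{-\beta H_\Lambda(J,\tau)}$$
to each $\tau$ agreeing with $\sigma$ outside $\Lambda$, where $Z_\Lambda$ is the normalising constant. A \emph{Gibbs state} is a probability measure whose conditional law in each finite $\Lambda$, given the spins outside $\Lambda$, is $\gamma^J_\Lambda$.

We use the following standard facts, valid for each fixed $J$; see \cite[Chapters 4 and 7]{Georgii}.
\begin{itemize}
\item[(G1)] Gibbs states exist. A Gibbs state is pure if and only if it is trivial on the tail $\sigma$-field. If $\pi$ is pure, then $\pi\otimes\pi$ is trivial on the tail $\sigma$-field of the pair $(\sigma,\sigma')$.
\item[(G2)] If $\nu$ is a Gibbs state, then for $\nu$-almost every $\sigma$ the weak limit $\pi^\sigma_J:=\lim_{R\to\infty}\gamma^J_{B_R}(\cdot\mid\sigma)$ exists and is a pure state. It is a version of $\nu$ conditioned on the tail $\sigma$-field, so $\nu=\int\pi^\sigma_J\,\nu(d\sigma)$.
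\item[(G3)] The Gibbs state is unique if and only if, for every cylinder set $C$, the oscillation of $\gamma^J_{B_R}(C\mid\sigma)$ in $\sigma$ tends to zero as $R\to\infty$. The kernels then converge to the unique state.
\end{itemize}

Our first estimate of the transition set concerns the case of uniqueness. If $\sigma,\sigma'$ are independent samples of a state $\pi$, the edge $e$ satisfies $\sigma_e\neq\sigma'_e$ with probability $\frac12(1-\pi(\sigma_e)^2)$.

\begin{lemma}\label{unique_soft}
The event that the Gibbs state is unique has probability zero or one. In the second case, the unique state $\pi_J$ satisfies
$$\EE\big[1-\pi_J(\sigma_\e)^2\big]\leq\kappa(\beta).$$
\end{lemma}

\begin{proof}
The event and the map $J\mapsto\pi_J$ are measurable by (G3). Multiplying a measure by $e^{\beta t\sigma_e}$ and normalising is a bijection from the Gibbs states for $J$ to those for the couplings in which $J_e$ is replaced by $J_e+t$. Uniqueness is therefore unaffected by changing finitely many couplings, and Kolmogorov's zero-one law applies.

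Assume uniqueness and fix an edge $e$. When $J_e$ is set to zero, the expectation of $\sigma_e$ in the unique state lies in $(-1,1)$, because the kernels $\gamma_\Lambda^J$ are positive. Write it as $\tanh c$, where $c$ depends only on the other couplings. The bijection gives $\pi_J(\sigma_e)=\tanh(\beta J_e+c)$. Now integrate $1-\tanh^2=\cosh^{-2}$ over $J_e$.
\end{proof}

\subsection{Minimisers of the energy}\label{energy}

The next two constructions improve a local rule on a sparse family of balls. Fix $R\geq1$. Using fresh labels, call a vertex $v$ a \emph{centre} if its label is the smallest in $B_{2R+2}(v)$, and call $B_R(v)$ its \emph{block}. The blocks are disjoint and no edge meets two of them. On $G$, each vertex is a centre with probability $\theta_R:=1/\#B_{2R+2}$.

\begin{proposition}\label{ground_limit}
If $Q$ has a finite first moment, there is a local limit $\mu$ such that $\mu_J$ is almost surely carried by ground states.
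\end{proposition}

\begin{proof}
The energy per vertex of a rule $f$ is $W(f):=-\frac d2\,\EE_f[J_\e\sigma_\e]$. It is bounded uniformly in $f$. Define
$$\Delta_R(J,\sigma):=H_{B_R}(J,\sigma)-\min\{H_{B_R}(J,\tau)\mid\tau=\sigma\text{ outside }B_R\}\geq0 .$$

Let $f$ be symmetric. Define $f^*$ by running $f$ to obtain $\sigma$, and then replacing the spins in each block by a uniformly chosen minimiser of the energy of that block, with boundary values $\sigma$. This is again a symmetric local rule. Denote its output by $\sigma^*$.

Let each centre $v$ send to each vertex $u$ the mass $\frac12\sum J_e(\sigma^*_e-\sigma_e)$, where the sum is over the edges at $u$ that meet $B_R(v)$. The centres are independent of $(J,\sigma)$, so the expected mass sent by $o$ is $\theta_R\,\EE_f[\Delta_R]$. The expected mass received by $o$ is $W(f)-W(f^*)$. By (\ref{MT}),
$$W(f^*)=W(f)-\theta_R\,\EE_f[\Delta_R].$$

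Choose symmetric rules $f_k$ along which $W$ tends to its infimum over all symmetric rules, and pass to a subsequence converging to a local limit $\mu$. Then $\EE_{f_k}[\Delta_R]\to0$ for every $R$. The function $\Delta_R$ depends on finitely many spins and is integrable in $J$ for each choice of them. By (\ref{convergence}), $\Delta_R=0$ almost surely under $\mu$, for every $R$.
\end{proof}

\subsection{Minimisers of the free energy}

In this subsection $G$ is sofic, and $Q$ has a density $p$ and a finite first moment. For a finite graph $\Gamma$ with $N$ vertices and a local rule $f$ with output $\sigma$ on $\Gamma$, put
$$F_\Gamma(f):=\frac1N\Big(\beta\,\EE[H_\Gamma(J,\sigma)]-\Ent(\sigma\mid J)\Big),\qquad F(f):=\liminf_{n\to\infty}F_{G_n}(f).$$
Here $\Ent$ is the conditional Shannon entropy and $H_\Gamma$ is the sum (\ref{EA}) over all edges of $\Gamma$. Since $0\leq\Ent(\sigma\mid J)\leq N\log2$, the functional $F$ is bounded.

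We shall vary the spins in a block and one of its couplings at the same time. Let $K$ be a Markov kernel on $\R$ that is reversible for $Q$ and has jumps of size at most $1/\beta$. Given $(J,\sigma,\e)$, sample $J'$ from $K(J_\e,\cdot)$ and set $a:=\beta(J'-J_\e)\in[-1,1]$. Let $\mathcal F_R$ be the $\sigma$-field generated by the spins in $B_{R+1}\setminus B_R$ and the couplings on the edges meeting $B_R$. On $G$, define
\begin{align*}
D_R(f)&:=\EE_f\big[\log Z_{B_R}(J,\sigma)+\beta H_{B_R}(J,\sigma)\big]-\Ent_f(\sigma|_{B_R}\mid\mathcal F_R),\\
L_R(f)&:=\EE_f\big[\log(\cosh a+t_R\sinh a)\big],
\end{align*}
where $t_R$ is the expectation of the edge variable at $\e$ under $\gamma^J_{B_R}(\cdot\mid\sigma)$.

The number $D_R(f)$ is the mean relative entropy of the law of $\sigma|_{B_R}$ given $\mathcal F_R$ with respect to the Gibbs kernel. In particular $D_R(f)\geq0$. The integrand in $L_R(f)$ lies in $[-1,1]$. The following comparison is proved in appendix \ref{appendix}.

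\begin{lemma}\label{comparison}
For every symmetric rule $f$, every $R\geq1$ and every kernel $K$ as above, there is a symmetric rule $f^*$ with
$$F(f^*)\leq F(f)-\theta_R\big(D_R(f)+L_R(f)\big).$$
\end{lemma}

\begin{proposition}\label{gibbs_limit}
There is a local limit $\mu$ such that $\mu_J$ is almost surely a Gibbs state and, for a sample $\sigma$ of $\mu_J$, the pure state $\pi=\pi^\sigma_J$ satisfies
$$\EE\big[1-\pi(\sigma_\e)^2\big]\leq\omega(\beta).$$
\end{proposition}

\begin{proof}
Choose symmetric rules $f_k$ along which $F$ tends to its infimum over all symmetric rules, and pass to a subsequence converging to a local limit $\mu$. By lemma \ref{comparison}, for each $R$ and $K$,
\begin{equation}\label{stationary}
\limsup_{k\to\infty}\big(D_R(f_k)+L_R(f_k)\big)\leq0 .
\end{equation}

\noindent
{\it Part 1: the Gibbs property.}\\
Take for $K$ the identity kernel. Then $L_R=0$, and so $D_R(f_k)\to0$. By Pinsker's inequality, for every bounded $\mathcal F_R$-measurable $g$ and every event $C$ determined by the spins in $B_R$,
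$$\EE_{f_k}\Big[g\cdot\big(\mathbf 1_C(\sigma)-\gamma^J_{B_R}(C\mid\sigma)\big)\Big]\longrightarrow0 .$$
The integrand is bounded and involves finitely many spins. By (\ref{convergence}), its expectation under $\mu$ is zero. So under $\mu$, the law of $\sigma|_{B_R}$ given $\mathcal F_R$ is the Gibbs kernel.

Fix a finite $\Lambda$ and let $B_R\supset\Lambda$. By consistency of the kernels, the law of $\sigma|_\Lambda$ given $\mathcal F_R$ and $\sigma|_{B_R\setminus\Lambda}$ is $\gamma^J_\Lambda$. As $R\to\infty$, these $\sigma$-fields increase to the one generated by $J$ and $\sigma|_{V\setminus\Lambda}$. By martingale convergence, $\mu_J$ is almost surely a Gibbs state.

\medskip\noindent
{\it Part 2: the transition set.}\\
Since $D_R\geq0$, (\ref{stationary}) and (\ref{convergence}) give $\EE[\log(\cosh a+t_R\sinh a)]\leq0$ under $\mu$, for every $K$. By (G2), $t_R$ converges almost surely to $m:=\pi(\sigma_\e)$. Bounded convergence yields
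\begin{equation}\label{one_edge}
\EE\big[\log(\cosh a+m\sinh a)\big]\leq0 .
\end{equation}

Now let $K$ be the Metropolis kernel that moves from $x$ to $x\pm1/\beta$ with probability $\frac12\alpha_\pm(x)$, where
$$\alpha_\pm(x):=\min\Big\{1,\frac{p(x\pm1/\beta)}{p(x)}\Big\},$$
and otherwise stays at $x$. (On the null set $\{p=0\}$ we put $\alpha_\pm=0$.) This kernel is reversible for $Q$. With $I:=\int|p(x+1/\beta)-p(x)|\,dx$ we have $\EE[1-\alpha_\pm(J_\e)]=I/2$.

Put $\ell_\pm:=\log(\cosh1\pm m\sinh1)\in[-1,1]$. Then (\ref{one_edge}) states that $\EE[\alpha_+\ell_++\alpha_-\ell_-]\leq0$. Since $\alpha_\pm\ell_\pm\geq\ell_\pm-(1-\alpha_\pm)$, it follows that $\EE[\ell_++\ell_-]\leq I$. On the other hand, concavity of the logarithm gives
$$\ell_++\ell_-=\log\big(1+(1-m^2)\sinh^21\big)\geq(1-m^2)\log\cosh^21\geq\tfrac56(1-m^2).$$
Hence $\EE[1-m^2]\leq\frac65I=\omega(\beta)$.
\end{proof}

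\section{Controlling the overlap}\label{control}

\subsection{Main lemma}

We now pass from the edges on which two replicas disagree to the vertices on which they disagree.

\begin{lemma}[Main lemma]\label{main}
Let $(J,\pi)$ be a random pair whose law is invariant under $\Aut(G)$, such that $\pi$ is almost surely a pure state for $J$. Then
$$(1-\rho)\,\EE\big[1-\pi(\sigma_o)^4\big]\leq\EE\big[1-\pi(\sigma_\e)^2\big].$$
\end{lemma}

\begin{proof}
Given $(J,\pi)$, let $\sigma,\sigma'$ be independent samples of $\pi$, and put $X_v:=\sigma_v\sigma'_v$. This process is invariant, $X_o^2=1$, and $\EE[X_\e]=\EE[\pi(\sigma_\e)^2]$.

By (G1), every event in $\mathcal T_X$ has conditional probability zero or one given $(J,\pi)$. It therefore agrees, up to a null set, with an event determined by $(J,\pi)$. Since $\EE[X_o\mid J,\pi]=\pi(\sigma_o)^2$, the variable $M$ in lemma \ref{ip} satisfies
$$M=\EE[\pi(\sigma_o)^2\mid\mathcal T_X],\qquad\text{so}\qquad\EE[M^2]\leq\EE[\pi(\sigma_o)^4].$$
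Lemma \ref{ip} now gives $\EE[\pi(\sigma_\e)^2]\leq\rho+(1-\rho)\EE[\pi(\sigma_o)^4]$, which is the stated inequality.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of theorem A]
Suppose that uniqueness has positive probability. By lemma \ref{unique_soft} it holds almost surely. The unique state $\pi_J$ is pure. By uniqueness it depends equivariantly on $J$ and is invariant under the spin flip, so $\pi_J(\sigma_o)=0$. The main lemma and lemma \ref{unique_soft} give
$$1-\rho\leq\EE\big[1-\pi_J(\sigma_\e)^2\big]\leq\kappa(\beta).$$
This proves the first assertion.

For the second, note that for every $\varepsilon>0$,
$$\kappa(\beta)\leq\sup_{x\in\R}Q([x-\varepsilon,x+\varepsilon])+\cosh^{-2}(\beta\varepsilon).$$
As $\varepsilon\to0$, the supremum decreases to the mass of the largest atom of $Q$, or to zero if there is none. Fix $\varepsilon$ for which it is below $1-\rho$, and take $\beta$ large.
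\end{proof}

\begin{proof}[Proof of theorem B]
Let $\mu$ be given by proposition \ref{gibbs_limit}. Given $J$, take independent samples $\sigma,\sigma'$ of $\mu_J$, and put $\pi:=\pi^\sigma_J$ and $\pi':=\pi_J^{\sigma'}$. Let $w_J$ be their common conditional law.

The state $\pi$ is the conditional law of $\sigma$ given the intersection over $R$ of the $\sigma$-fields generated by $J$ and $\sigma|_{V\setminus B_R}$. This intersection does not depend on the base vertex. Hence $\pi$ depends equivariantly on $(J,\sigma)$, up to null sets, and the law of $(J,\pi)$ is invariant. By the main lemma and proposition \ref{gibbs_limit},
\begin{equation}\label{order}
\EE[\pi(\sigma_o)^2]\geq\EE[\pi(\sigma_o)^4]\geq1-\frac{\omega(\beta)}{1-\rho}>0 .
\end{equation}

The event $A=\{\pi=\pi'\}$ is invariant, so by lemma \ref{zero_one}(b) its probability is zero or one. If it were one, $w_J$ would almost surely be a point mass, and $\pi=\mu_J$ by (G2). Then $\pi(\sigma_o)=0$ by flip symmetry, contradicting (\ref{order}). Thus $\PP(A)=0$, which means that $w_J$ is almost surely atomless. The pure states form a Borel subset of a compact metric space. Since this set carries an atomless probability measure, it has the cardinality of the continuum.

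Finally, by (G2) and lemma \ref{zero_one}(a),
$$\EE[\pi(\sigma_\e)\pi'(\sigma_\e)]=\EE[\mu_J(\sigma_\e)^2]=\EE[\sigma_\e\sigma'_\e]\leq\rho .$$
Together with $\EE[\pi(\sigma_\e)^2]\geq1-\omega(\beta)$, this gives the second inequality of the theorem.
\end{proof}

\begin{proof}[Proof of theorem C]
Let $\mu$ be given by proposition \ref{ground_limit}, and let $\sigma,\sigma'$ be independent samples of $\mu_J$. Lemma \ref{zero_one}(a) gives $\PP(\sigma_\e\neq\sigma'_\e)\geq(1-\rho)/2$. The invariant event $\{\sigma=\sigma'\}$ therefore has probability less than one, and hence zero by lemma \ref{zero_one}(b). So $\mu_J$ is almost surely atomless. It is carried by the closed set of ground states, which must then have the cardinality of the continuum.
\end{proof}

\appendix

\section{Comparison of free energies}\label{appendix}

\begin{proof}[Proof of lemma \ref{comparison}]
On any graph with degrees at most $d$, define $f^*$ as follows, using fresh labels at each step.
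\begin{enumerate}
\item Choose the set $S$ of centres as in section \ref{energy}. For each $v\in S$ that is not isolated, choose a uniform edge $e_v$ at $v$.
\item Sample $\tilde J_{e_v}$ from $K(J_{e_v},\cdot)$ for each of these edges, and put $\tilde J_e:=J_e$ on all other edges.
\item Run $f$ with the couplings $\tilde J$, and call its output $\tilde\sigma$.
\item Independently for each $v\in S$, resample the spins in $B_R(v)$ from the kernel $\gamma^J_{B_R(v)}(\cdot\mid\tilde\sigma)$. Call the result $\sigma$.
\end{enumerate}

This is a local rule. Since $K$ preserves $Q$, the couplings $\tilde J$ have the same law as $J$ and are independent of $(S,(e_v))$. So $(\tilde J,\tilde\sigma)$ is independent of $(S,(e_v))$ and has the law given by $f$. By reversibility, conditionally on all these variables, $J_{e_v}$ has law $K(\tilde J_{e_v},\cdot)$. The kernels in step 4 commute with the spin flip, so $f^*$ is symmetric.

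Let the graph now be a finite graph $\Gamma$ with $N$ vertices, and put $\Xi:=(S,(e_v),J,\tilde J)$. Let $O$ be the set of vertices outside all blocks. On $O$ we have $\sigma=\tilde\sigma$, and on the edges contained in $O$ we have $J=\tilde J$. The following quantity is thus common to the two configurations:
$$\Theta:=-\beta\,\EE\Big[\sum_{e\subset O}J_e\sigma_e\Big]-\Ent(\sigma|_O\mid\Xi).$$

Conditioning reduces entropy, so $\Ent(\sigma\mid J)\geq\Ent(\sigma\mid\Xi)$. Given $\Xi$ and $\sigma|_O$, the blocks are independent with Gibbs laws. For such a law, $\beta$ times the mean energy minus the entropy equals $-\log Z$. The chain rule gives
\begin{equation}\label{after}
NF_\Gamma(f^*)\leq\Theta-\EE\Big[\sum_{v\in S}\log Z_{B_R(v)}(J,\tilde\sigma)\Big].
\end{equation}

For the original rule we have $\Ent(\tilde\sigma\mid\tilde J)=\Ent(\tilde\sigma\mid\Xi)$. Let $\mathcal F_R(v)$ be generated by $\tilde\sigma$ on the outer boundary of $B_R(v)$ and by $\tilde J$ on the edges meeting $B_R(v)$. The outer boundary of each block lies in $O$. Subadditivity of entropy and independence of $S$ from $(\tilde J,\tilde\sigma)$ give
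$$\Ent(\tilde\sigma\mid\tilde\sigma|_O,\Xi)\leq\sum_v\PP(v\in S)\,\Ent\big(\tilde\sigma|_{B_R(v)}\mid\mathcal F_R(v)\big).$$
Let $D(v)\geq0$ be defined as $D_R(f)$, but on $\Gamma$ and at the vertex $v$. The chain rule then yields
\begin{equation}\label{before}
NF_\Gamma(f)\geq\Theta-\EE\Big[\sum_{v\in S}\log Z_{B_R(v)}(\tilde J,\tilde\sigma)\Big]+\sum_v\PP(v\in S)\,D(v).
\end{equation}

Among the edges meeting $B_R(v)$, the couplings $J$ and $\tilde J$ differ only on $e_v$. Put $a:=\beta(J_{e_v}-\tilde J_{e_v})$, and let $t$ be the expectation of the edge variable at $e_v$ under $\gamma^{\tilde J}_{B_R(v)}(\cdot\mid\tilde\sigma)$. Then
$$\frac{Z_{B_R(v)}(J,\tilde\sigma)}{Z_{B_R(v)}(\tilde J,\tilde\sigma)}=\cosh a+t\sinh a .$$
Let $L(v)\in[-1,1]$ be the expected logarithm of this ratio given $v\in S$, with $L(v)=0$ if $v$ is isolated. Subtracting (\ref{before}) from (\ref{after}), we obtain
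$$F_\Gamma(f^*)\leq F_\Gamma(f)-\frac1N\sum_v\PP(v\in S)\big(D(v)+L(v)\big).$$

If the ball of radius $r(f)+2R+2$ around $v$ is isomorphic to the corresponding ball of $G$, the summand equals $\theta_R(D_R(f)+L_R(f))$. Every other summand is at least $-1$. For $\Gamma=G_n$, the proportion of these other vertices tends to zero. Taking the lower limit in $n$ completes the proof.
\end{proof}

\end{document}
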